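# Linear systems on general abelian varieties and the conjecture of Debarre, Hulek and Spandaw

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a general polarization of type $(1,\dots,1,d)$ in dimension $g\ge3$ is very ample if and only if $d\ge 2g+3$. The previous sufficient condition was $d>2^g$. We also prove the Debarre–Hulek–Spandaw conjecture on the ramification and double loci of these linear systems, except in the one case where it was known to fail. For arbitrary types, we determine exactly when the general polarization is base point free, and we give a very ampleness criterion that is linear in $g$.

## 1. Introduction

We work over $\mathbb C$. Let $L$ be an ample line bundle of type $(d_1,\dots,d_g)$ on an abelian variety $A$. Put $\chi=h^0(L)=d_1\cdots d_g$, and let $\varphi_L$ be the map given by $|L|$. For $d_1\ge2$, the theorems of Lefschetz and Ohbuchi decide whether $L$ is base point free or very ample [BL, Ch. 4]. The regularity theory of Pareschi and Popa [PP] extends such theorems in many directions. The difficult case is the primitive one, $d_1=1$.

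### Previous results

For general $(A,L)$ of type $(1,\dots,1,d)$, the following was known.

* For $g=2$, $L$ is very ample if and only if $d\ge5$ (Ramanan [R]).
* $L$ is base point free if and only if $d>g$, the map $\varphi_L$ is birational for $d\ge g+2$, and $L$ is very ample for $d>2^g$ (Debarre–Hulek–Spandaw [DHS]).
* For $d>g\ge3$, [DHS, Conjecture 4] predicts that $\varphi_L$ ramifies in dimension $2g-d$ and is an embedding outside a set of dimension $2g+1-d$. Iyer [Iy] disproved this for $d=2g+2$, by showing that $L$ is then never very ample.

For arbitrary types, Ito [I2], improving on Hwang–To [HT], proved that the general $L$ is projectively normal if $\chi>2^{2g-1}$. See also [I1]. Projective normality requires $\chi\ge2^{g+1}-1$, so it cannot lead to subexponential bounds for very ampleness. The estimates in [I2] also give base point freeness when $d_g>1+\sum_{i<g}1/d_i$. Primitive types $(1,\dots,1,2,\dots,2)$ always have base points [NR].

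### New results

A set of negative dimension is understood to be empty.

**Theorem A.** *Let $(A,L)$ be general of type $(1,\dots,1,d)$, with $d>g\ge3$.*

1. *$L$ is very ample if and only if $d\ge2g+3$.*
2. *The ramification locus of $\varphi_L$ has dimension $2g-d$.*
3. *The locus where $\varphi_L$ is ramified or not injective has dimension $2g+1-d$, unless $d=2g+2$. In that case it is finite and nonempty.*

Thus the conjecture of [DHS] holds for every $d\neq2g+2$. Part 1 is new for all $g\ge4$.

**Corollary.** *For $g\ge3$, the smallest degree of a $g$-dimensional abelian variety embedded in a projective space is $(2g+3)\,g!$.*

**Theorem B.** *A general polarization of type $(d_1,\dots,d_g)$ with $d_1=1$ is base point free if and only if $\chi>g$ and $d_g\ge3$.*

**Theorem C.** *Let $d_1=1$. The types $(1,\dots,1,2,\dots,2)$ and $(1,\dots,1,2,\dots,2,4)$, where the $2$'s may be absent, are never very ample. A general polarization of any other type is very ample if*
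$$\chi\ge54g\qquad\text{or}\qquad(1-6/d_g)\,\chi\ge2g .$$

The condition $\chi\ge 2g+3$ is necessary for all types when $g\ge3$. So the first bound has the correct order, and the second is asymptotically sharp as $g,d_g\to\infty$. We do not obtain the exact list of very ample types outside Theorem A.

### Method

As in [DHS], we degenerate theta functions. We do not try to embed the degenerate fibre. Instead we follow a linear relation that witnesses the failure of very ampleness, lowering the dimension by one at each step. At each step the support of the relation gains at most two points, except for one step where it may gain four. After $g-1$ steps we have a dependent subscheme of length at most $2g+2$ on an elliptic normal curve of degree $d$. This forces $d\le2g+2$.

## 2. Patterns

Let $D=(d_1,\dots,d_r)$ be any tuple of positive integers, also viewed as a diagonal matrix. The order of its entries is immaterial. For $\tau$ in the Siegel space, put $A_\tau=\mathbb C^r/(\tau\mathbb Z^r+D\mathbb Z^r)$. The functions
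$$\theta_k(z)=\sum_{x\in k+\mathbb Z^r}\exp(\pi i\,x^t\tau x+2\pi i\,x^tz),\qquad k\in D^{-1}\mathbb Z^r/\mathbb Z^r,$$
form a basis of the sections of a line bundle $L$ representing the polarization. Write $\Theta_\tau(z)=(\theta_k(z))_k$.

A finite subscheme $Z$ is *dependent* if $H^0(L)\to H^0(L|_Z)$ is not surjective. For a union of points and tangent vectors, this means that the corresponding vectors $\Theta_\tau(p)$ and $\partial_v\Theta_\tau(p)$ are linearly dependent.

Let $\Gamma=\mathbb Z^N$. A *parameter* is a pair $(\tau,a)$, where $a:\Gamma\to\mathbb C^r$ is a homomorphism. We also regard $a$ as a map to $A_\tau$.

* A *pattern of type I* is a pair $P=(T,T')$ of finite subsets of $\Gamma$. Its length is $|P|=|T|+|T'|$. A *realization* is a set $(z+a(T))\cup(z'+a(T'))$ of $|P|$ distinct points of $A_\tau$.
* A *pattern of type II* is a pair $P=[S,U]$ of disjoint finite subsets of $\Gamma$. Its length is $|P|=2|S|+|U|$. A *realization* is given by a point $z$ and a vector $v\neq0$. It consists of the points $z+a(U)$ and of the length two schemes in direction $v$ at the points $z+a(S)$.

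A pattern of type I is *admissible* if $T$ and $T'$ are each affinely independent. A pattern of type II is *admissible* if no element of $S\cup U$ is the midpoint of two distinct elements of $S$.

The parameter space covers an irreducible algebraic variety, namely a fibre power of a universal abelian variety with level structure. On this variety, the existence of a dependent realization of $P$ is a constructible condition. The dimensions considered in §5 are constructible functions on it.

Call a parameter *very general* if all these countably many data take their generic values, if $a:\Gamma\to A_\tau$ is injective, and if the Hodge ring of $A_\tau$ is generated by $c_1(L)$. The last property is generic by Mattuck's theorem [BL, §17.4]. Very general parameters are dense, and it suffices to prove our theorems for them.

We call $P$ *bad for $D$* if it has a dependent realization at a very general parameter. The general $L$ has a base point exactly when $(\{0\},\emptyset)$ is bad. It fails to be very ample exactly when $(\{0\},\{0\})$ or $[\{0\},\emptyset]$ is bad.

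## 3. Lowering the dimension

We pass from a tuple $(D,\ell)$ of length $r+1$ to the tuple $D$ of length $r\ge1$. Theorems A and B use only $\ell=1$.

### 3.1. The degeneration

Fix a very general parameter for $D$ and $\Gamma\oplus\mathbb Z$, written as $\tau_0$ and $(\nu,n)\mapsto a_0(\nu)+nb_0$. Put $B=A_{\tau_0}$. Fix also a homomorphism $\beta:\Gamma\to\mathbb R$ with
$$\beta(\nu)\notin\mathbb Q\quad\text{for all }\nu\ne0. \tag{1}$$

Write period matrices for $(D,\ell)$ as
$$\tau^+=\begin{pmatrix}\tau&\ell b\\ \ell b^t&\ell^2\rho\end{pmatrix},$$
and denote the point $(z,\ell w)\in\mathbb C^r\times\mathbb C$ by $(z,w)$. In these coordinates $(\ell b,\ell\rho)$ is a period. The vector $\Theta_{\tau^+}(z,w)$ consists of $\ell$ blocks, indexed by $j\in\mathbb Z/\ell$. The $j$-th block is
$$\sum_{n\equiv j\ (\ell)}c_n(w)\,\Theta_\tau(z+nb),\qquad c_n(w)=\exp(\pi i\rho n^2+2\pi inw). \tag{2}$$

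Choose a sequence of very general parameters $(\tau^+,(a,\tilde a))$ for $(D,\ell)$ and $\Gamma$ such that
$$\tau\to\tau_0,\quad b\to b_0,\quad a\to a_0,\quad R:=\pi\operatorname{Im}\rho\to\infty,\quad -\frac{\operatorname{Im}\tilde a}{\operatorname{Im}\rho}\to\beta .$$
We suppress the index of the sequence and write $A=A_{\tau^+}$.

All limits and assertions about sequences are taken along a fixed nonprincipal ultrafilter. Thus bounded sequences converge, and any two sequences are comparable in order of magnitude. In a family of sequences $(x_i)$, an index $i$ is *dominant* if $x_i\ne0$ and $x_k/x_i$ is bounded for every $k$.

A sequence $(z,w)$ is *bounded* if $z$ and $\operatorname{Im}w/\operatorname{Im}\rho$ are bounded. Every sequence of points of $A$ has bounded representatives, for instance in the fundamental parallelepiped. We then put $z_0=\lim z$ and define the *height*
$$y(w)=\lim\,(-\operatorname{Im}w/\operatorname{Im}\rho).$$
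With $y=y(w)$,
$$|c_n(w)|=\exp\big(-R\,(n^2-2n(y+o(1)))\big). \tag{3}$$

Suppose that a pattern $P$ has a dependent realization on each $A$. Let $(z,w)$, and $(z',w')$ in type I, be bounded representatives of its defining points. There are three cases.

* **Separated.** $P$ has type I, and $z_0'-z_0\notin a_0(\Gamma)+\mathbb Z\ell b_0$ in $B$.
* **Colliding.** $P$ has type I, and $z_0'-z_0\in a_0(\Gamma)+\mathbb Z\ell b_0$. Subtract from $(z',w')$ a suitable period and a vector $(a,\tilde a)(\mu)$, and replace $T'$ by $T'+\mu$, so that $z'-z\to0$. Put $S=T\cap T'$.
* **Tangent.** $P=[S,U]$ has type II.

**Proposition 1.** *Let $m=|P|$. There is a pattern $P^+$ in $\Gamma\oplus\mathbb Z$ with a dependent realization on $B$, defined by the point $z_0$ (and $z_0'$ in type I). Its type and an upper bound for its length are as follows.*

| Case | Type of $P^+$ | Bound for any $\ell$ | Bound for $\ell=1$, $P$ admissible |
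|---|---|---|---|
| separated | I | $m/\ell+2$ | $m+2$ |
| colliding | II | $m/\ell+4$ | $m+4$ |
| tangent | II | $m/\ell+3$ | $m+2$ |

*In particular $P^+$ is bad for $D$. If $\ell=1$ and $P$ is admissible, then $P^+$ is admissible. If $\ell=1$ and $P=(T,\emptyset)$, we can take $P^+=(T^+,\emptyset)$ with $|T^+|\le|T|+1$.*

The proof occupies the rest of this section.

### 3.2. The limit of a relation

Call the elements of $S$ *double labels*, and the other elements of the pattern *simple labels*. In the separated case all labels are simple, and $T,T'$ are treated as disjoint index sets.

Put $(z_\nu,w_\nu)=(z+a(\nu),w+\tilde a(\nu))$, using $(z',w')$ instead for simple labels from $T'$. Write $y_\nu=y(w_\nu)$ and $E_{\nu,n}=\Theta_\tau(z_\nu+nb)$. For double labels we need some more notation.

In the colliding case, put $\varepsilon=|z'-z|$, $u=e^{2\pi i(w'-w)}$, $\gamma_n=u^n$, and
$$G_{\nu,n}=\big(\Theta_\tau(z'+a(\nu)+nb)-E_{\nu,n}\big)/\varepsilon .$$
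Here $\varepsilon\to0$. If $S\neq\emptyset$, then $(u,\varepsilon)\ne(1,0)$, since the points of a realization are distinct.

In the tangent case, with direction $(v_z,v_w)$, put $\varepsilon=|v_z|$, $u=1$, $\eta=2\pi iv_w$, $\gamma_n=\eta n$, and
$$G_{\nu,n}=\partial_{v_z}\Theta_\tau(z_\nu+nb)/\varepsilon .$$
Here $(\eta,\varepsilon)\ne(0,0)$.

In both cases $G_{\nu,n}\to\partial_v\Theta_{\tau_0}(z_0+a_0(\nu)+nb_0)$, for a unit vector $v$ independent of $\nu$ and $n$. If $\varepsilon=0$, the vectors $G_{\nu,n}$ do not occur below and $v$ is arbitrary.

By (2), a nontrivial linear relation on $A$ gives one relation in each block. The coefficients are
$$\begin{aligned}
&\text{$\nu$ simple:}&&\alpha_\nu c_n(w_\nu)\ \text{ on }E_{\nu,n};\\
&\text{$\nu$ double:}&&(\alpha_\nu+\alpha'_\nu\gamma_n)\,c_n(w_\nu)\ \text{ on }E_{\nu,n},\qquad \alpha'_\nu\varepsilon u^nc_n(w_\nu)\ \text{ on }G_{\nu,n}.
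\end{aligned}\tag{4}$$

Along a residue class modulo $\ell$, each factor multiplying $c_n$ in (4) satisfies the linear recurrence with characteristic polynomial $(t-1)(t-u^\ell)$. Also $|u|^{\pm1}\le e^{CR}$ for some constant $C$. So this factor is at most $e^{C'R(1+|n|)}$ times the larger of its two values with index in $[0,2\ell)$.

By (3), there is therefore a constant $n_1$ with the following property. A coefficient with $|n|>n_1$ is at most $e^{-Rn^2/4}$ times the largest coefficient in its block. On the other hand, $|E_{\nu,n}|$ and $|G_{\nu,n}|$ are at most $e^{C''(1+n^2)}$.

Multiply each nonzero block $j$ by the number $\lambda_j>0$ that makes its largest coefficient have modulus $1$. The estimates above let us pass to the limit term by term. We get a nontrivial finite relation on $B$.

The pairs $(\nu,n)$ that occur in this relation form a pattern $P_j$ with a dependent realization. In the separated case $P_j$ has type I. Its points are distinct because all its indices $n$ are congruent modulo $\ell$. In the other cases $P_j$ has type II, and its double labels are those where the coefficient of $G_{\nu,n}$ has nonzero limit.

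### 3.3. Counting the surviving terms

Let $\lambda_n\ge0$ be sequences that are $\ell$-periodic in $n$ and not all zero. For a sequence $w$ of finite height, put $x_n=\lambda_nc_n(w)$. Let $M(w)$ be the set of dominant indices of $(x_n)$.

When all $\lambda_n$ are positive and there are double labels, introduce formal basis vectors $e_n,f_n$. Let $\Pi(w)$ be the plane spanned by
$$\sum_n x_ne_n\qquad\text{and}\qquad\sum_n x_n(\gamma_ne_n+\varepsilon u^nf_n).$$
Its Plücker coordinates are
$$p(e_k,e_n)=x_kx_n(\gamma_n-\gamma_k),\qquad p(e_k,f_n)=\varepsilon x_kx_nu^n,\qquad p(f_k,f_n)=0 .$$
Call two basis vectors *adjacent* if their Plücker coordinate is dominant. Let $F(w)$ be the set of basis vectors that are adjacent to some other one. The estimate of §3.2, applied in each index, shows that $M(w)$ and $F(w)$ are finite and nonempty.

**Lemma 2.** *Let $w_1,\dots,w_q$ have heights that are distinct modulo $\ell$.*

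(a) $\sum_i(|M(w_i)|-1)\le\sum_i(\max M(w_i)-\min M(w_i))\le\ell$.

(b) *The dominant coordinates of any nonzero vector of $\Pi(w)$ lie in $F(w)$.*

(c) *If $f_n\in F(w)$, then $n\in M(w)$ and $e_n$ is adjacent to $f_n$.*

(d) $\sum_i(|F(w_i)|-2)\le2\ell$.

*Proof.* (a) Suppose $y(w)<y(\hat w)$, $n\in M(w)$ and $\hat n\in M(\hat w)$. Then the ratio
$$\frac{c_{\hat n}(w)\,c_n(\hat w)}{c_n(w)\,c_{\hat n}(\hat w)}$$
is bounded, so $n\le\hat n$ by (3).

Replacing $w$ by $w-\ell\rho$ adds $\ell$ to the height and translates $M(w)$ by $\ell$. So we may assume $y(w_1)<\dots<y(w_q)<y(w_1)+\ell$. The intervals $[\min M(w_i),\max M(w_i)]$ then have disjoint interiors and lie in an interval of length $\ell$.

(b) Let $i,j$ be adjacent basis vectors. Every $X\in\Pi(w)$ satisfies $X_kp_{ij}=X_ip_{kj}+X_jp_{ik}$. If $X_k$ is dominant, then $p_{kj}$ or $p_{ik}$ must be dominant.

(c) Suppose $e_k$ is adjacent to $f_n$. Then $k\in M(w)$, and $n$ is dominant for the family $(x_iu^i)$. If $u$ and $u^{-1}$ are both bounded, the assertion follows.

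Otherwise we are in the colliding case, so $\varepsilon\to0$. If $k\ne n$, then $u^n/(u^n-u^k)$ is bounded. Hence $p(e_k,f_n)/p(e_k,e_n)\to0$, a contradiction. So $k=n$.

(d) Give a pair of basis vectors with indices $k,n$ the *weight* $k+n$. Let $\sigma(w)$ be the difference between the largest and smallest weights of adjacent pairs.

Each Plücker coordinate is $e^{2\pi i(k+n)w}$ times a factor independent of $w$. Replacing $w$ by $w-\ell\rho$ shifts both indices by $\ell$, up to a common scalar. The argument for (a) therefore gives $\sum_i\sigma(w_i)\le2\ell$. It remains to prove $|F(w)|-2\le\sigma(w)$.

The Plücker relation $p_{ij}p_{kl}=p_{ik}p_{jl}-p_{il}p_{jk}$ shows:

> If $i,j$ are adjacent, then every element of $F(w)$ is adjacent to $i$ or to $j$.

Write $F(w)=\{e_k:k\in I\}\cup\{f_n:n\in J\}$. If $J\neq\emptyset$, apply this statement to the pairs $e_n,f_n$ from (c). Every element of $I+J$ is then the weight of an adjacent pair. So $\sigma(w)\ge|I|+|J|-2$.

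Now let $J=\emptyset$, and let $k<n$ be the extreme elements of $I$. If $e_k,e_n$ are adjacent, each other $i\in I$ contributes a weight $k+i$ or $i+n$. Together with $k+n$, these are $|I|-1$ distinct weights. If $e_k,e_n$ are not adjacent, they have a common neighbour, and $\sigma(w)\ge n-k\ge|I|-1$. ∎

For $\ell=1$, formula (3) shows that $M(w)$ consists of integers nearest to $y(w)$. So it is a single integer or two consecutive integers, and the latter requires $y(w)\in\frac12+\mathbb Z$.

**Lemma 3.** *Consider the tangent case with $\ell=1$. If $s\in S$ and $y_s\notin\frac12\mathbb Z$, then $|F(w_s)|\le3$. If equality holds for two distinct such labels $s,s'$, then $y_s+y_{s'}\in\mathbb Z$.*

*Proof.* Let $n$ and $n'$ be the nearest and second nearest integers to $y_s$. By (3), the only possible adjacent pairs are $e_n,f_n$ and $e_n,e_{n'}$. If both occur, then
$$\lim R^{-1}\log|\varepsilon/\eta|=2\operatorname{dist}(y_s,\mathbb Z)-1 .$$
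The left side does not depend on $s$. So two such labels satisfy $y_s\pm y_{s'}\in\mathbb Z$, and (1) excludes the minus sign. ∎

### 3.4. Proof of Proposition 1

Suppose first that every block has a nonzero coefficient. Use the normalizing factors $\lambda_n$ of §3.2. All normalized coefficients have modulus at most $1$, so one with nonzero limit is dominant among those with the same label. By Lemma 2(b) and (c),
$$\sum_j|P_j|\le m+\sum_{\nu\text{ simple}}(|M(w_\nu)|-1)+\sum_{\nu\text{ double}}(|F(w_\nu)|-2). \tag{5}$$

By (1), Lemma 2(a) applies to the simple labels in each of $T$, $T'$ and $U$, and Lemma 2(d) applies to $S$. So the right side is at most $m+2\ell$, $m+4\ell$ and $m+3\ell$ in the three cases. Take for $P^+$ the shortest $P_j$.

Suppose next that all coefficients in some block $j_0$ vanish. By (4), we are in the colliding case, with $\varepsilon=0$ and $u^\ell=1\ne u$. Moreover the simple labels have coefficient zero, and the remaining coefficients are $\alpha_\nu'(u^n-u^{j_0})c_n(w_\nu)$.

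At least $\ell/2$ blocks are then nonzero. Apply Lemma 2(a) with the periodic factors $\lambda_n|u^n-u^{j_0}|$, taken to be $0$ on the zero blocks. The total length is at most $|S|+\ell\le m/2+\ell$. So some $P_j$ has length at most $m/\ell+2$.

Now let $\ell=1$ and let $P$ be admissible. In the tangent case, (5) gives $|P^+|\le m+2$ unless the two sums are $1$ and $2$. In that event some $\nu\in U$ has $y_\nu\in\frac12+\mathbb Z$. By (1), all $y_s$ with $s\in S$ are irrational. Lemma 3 gives $s\ne s'$ with $y_s+y_{s'}\in\mathbb Z$. Hence $\beta(s+s'-2\nu)\in\mathbb Z$, so $s+s'=2\nu$. This contradicts admissibility.

It remains to check that $P^+$ is admissible. In the separated case, each element of $T$ has at most one lift $(\nu,n)$, except that one element may have two. The same holds for $T'$. This preserves affine independence. It also proves the assertion about $(T,\emptyset)$, where $z'$ plays no role.

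In the other cases, no label of $P$ is the midpoint of two distinct double labels. In the colliding case this holds because $S\cup\{\nu\}$ always lies in $T$ or in $T'$. A midpoint relation in $P^+$ would therefore involve two double labels $(s,n)$ and $(s,n')$ over the same $s$. By Lemma 2(c), $n$ and $n'$ are consecutive, so their midpoint is not an integer. ∎

## 4. Very ampleness

**Proposition 4.** *Let $D_0$ be a nonempty tuple obtained from $D$ by deleting $k$ entries equal to $1$. Let $L$ be general of type $D$.*

(a) *If $L$ has a base point, some admissible $(T,\emptyset)$ with $|T|\le k+1$ is bad for $D_0$.*

(b) *If $L$ does not separate tangent vectors, some pattern of type II and length at most $2k+2$ is bad for $D_0$.*

(c) *If $L$ is not very ample, some pattern of type I and length at most $2k+2$, or of type II and length at most $2k+4$, is bad for $D_0$.*

*Proof.* Apply Proposition 1 with $\ell=1$ a total of $k$ times, starting from the patterns at the end of §2. The colliding case occurs at most once, because type II never returns to type I. ∎

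Take $D_0=(d)$ and $k=g-1$. On an elliptic curve with a line bundle of degree $d$, every dependent subscheme has length at least $d$. Hence **the general $L$ of type $(1,\dots,1,d)$ is very ample for $d\ge2g+3$, and $\varphi_L$ is unramified for $d\ge2g+1$.**

The converse for very ampleness is due to Iyer [Iy]. Her argument works for all types, as follows.

Let $L$ be very ample, let $g\ge3$, and let $t$ be the number of even $d_i$. Since $\theta_k(-z)=\theta_{-k}(z)$, the space of odd sections has dimension $h=(\chi-2^t)/2$. A common zero $z$ of the odd sections satisfies $\varphi_L(z)=\varphi_L(-z)$. So it is a $2$-torsion point, the involution acts trivially on $L_z$, and the odd sections generate the maximal ideal there. By the holomorphic Lefschetz formula, the involution acts trivially on the fibre at exactly $2^{g-1}(2^g+2^t)$ of the $2$-torsion points.

If $h\le g$, finiteness of the common zero set forces $h=g$, and then
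$$g!\,(2g+2^t)=L^g\le2^{g-1}(2^g+2^t).$$
This is false for $g\ge3$. Therefore $\chi\ge2g+2+2^t\ge2g+3$. Since $L^g=g!\,\chi$, this proves Theorem A(1) and the Corollary.

## 5. The ramification and double loci

We now keep track of dimensions. We consider three kinds of *marked patterns*, each with a marked point of its realizations:

* a *free* pattern of type I, with marked point $z'-z$;
* a *linked* pattern of type I, where we fix $k\ge1$ and $\mu\in\Gamma$, allow only realizations with $k(z'-z)=a(\mu)$, and mark $z$;
* a pattern of type II, with marked point $z$.

Let $\Delta(P)$ be the constructible set of marked points of dependent realizations. Let $\delta(P)$ be its dimension at a very general parameter.

**Proposition 5.** *Let $P$ be an admissible marked pattern for the type $(1,\dots,1,d)$ in dimension $g\ge1$. If $\delta(P)\ge1$, then*
$$d+\delta(P)\le\begin{cases}|P|+2g-1&\text{in type I},\\ |P|+2g-2&\text{in type II}.\end{cases}$$

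*Proof.* For $g=1$ we have $|P|\ge d$. In type II we have $|P|\ge d+1$, since a general translate of a divisor of degree $d$ does not belong to $|L|$. This proves the case $g=1$.

Let $g=r+1\ge2$, and use §3 with $\ell=1$. Put $j=\delta(P)$ and $j'=\min(j,r)$. Let $X\subset B$ be the union of $a_0(\Gamma)+\mathbb Zb_0$ and the closures of all $\Delta(P')$ with $\delta(P')<j'$, where $P'$ runs over the marked patterns in $\Gamma\oplus\mathbb Z$. This is a countable union of subvarieties of dimension less than $j'$.

*Claim.* The dependent realizations of $P$ can be chosen so that the marked point has a bounded representative $(x,\omega)$ with $x_0=\lim x\notin X$. If $j=g$, we can also arrange that
$$y(\omega)\notin\mathbb Q+\mathbb Q\beta(\Gamma). \tag{6}$$

If $j=g$, then $\Delta(P)$ is dense in $A$. We can prescribe $x_0$ and $y(\omega)$ arbitrarily, and the claim follows.

Let $j\le r$. Write points of $A$ as $\tau^+p+\operatorname{diag}(D,1)\,q$, with $p,q\in[0,1]^g$. Let $Y$ be a $j$-dimensional component of the closure of $\Delta(P)$. Its class is a positive multiple of $c_1(L)^{g-j}$, and $c_1(L)=\pm\sum d_i\,dp_i\wedge dq_i$. Hence the map
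$$(p_1,q_1,\dots,p_j,q_j):Y\to(\mathbb R/\mathbb Z)^{2j}$$
has nonzero degree and is surjective.

Let $\psi:B\to(\mathbb R/\mathbb Z)^{2j}$ be given by the same coordinates on $B$. The set $\psi(X-[0,1]b_0)$ has measure zero, since $X-[0,1]b_0$ has real dimension at most $2j-1$. Choose a value $t$ outside it. Choose points of $Y$ with coordinates $t$, and move them by $o(1)$ into $\Delta(P)$. Then $\psi(x_0-(\lim p_g)b_0)=t$, so $x_0\notin X$. This proves the claim.

Now apply Proposition 1. If $P$ is free, the claim excludes a collision, and we mark $P^+$ as free.

If $P$ is linked, the link gives, for some integer $n$,
$$k(z_0'-z_0)=a_0(\mu)+nb_0\ \text{ in }B,\qquad k\,(y(w')-y(w))=\beta(\mu)-n .$$
In the separated case, $P^+$ is therefore linked. In the colliding case, after the normalization in §3.1, injectivity of $(a_0,b_0)$ gives $\mu=0$ and $n=0$. So $y(w')=y(w)$, and the simple labels contribute at most $1$ in total to (5).

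In every case $x_0\in\Delta(P^+)\setminus X$, so $\delta(P^+)\ge j'$. We claim the following bounds for $|P^+|-|P|$.

| | I to I | linked to II | II to II |
|---|---|---|---|
| $j<g$ | 2 | 3 | 2 |
| $j=g$ | 1 | 2 | 1 |

The first row has been proved. For the second, use (5) and (6).

* If $P$ is free, labels in $T$ and in $T'$ cannot both have half-integral height.
* If $P$ is linked, no label has half-integral height.
* In type II, no $y_\nu$ and no sum $y_s+y_{s'}$ is rational, so Lemma 3 applies.

In each of the six cases, the inductive inequality for $P^+$ gives the inequality for $P$. ∎

**Proof of Theorem A(2) and (3).** Apply Proposition 5 to $[\{0\},\emptyset]$. If the ramification locus has dimension $j\ge1$, then $j\le2g-d$. By §4 this locus is empty for $d>2g$.

Next let $W$ be a component of dimension $j\geq 1$ of
$$\{(z,z'):z\ne z',\ \varphi_L(z)=\varphi_L(z')\}.$$
We use an observation from [DHS]. If $\varphi_L(z)=\varphi_L(z+c)$ along a curve, then $t_c^*L\otimes L^{-1}$ is trivial on that curve. Since $A$ is simple, $c$ is torsion.

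So the difference map on $W$ is either generically finite onto its image, or constant with torsion value. Apply Proposition 5 to $(\{0\},\{0\})$, marked as free in the first case and as linked in the second. We get $j\le2g+1-d$.

These are the required upper bounds. The reverse inequalities are [DHS, Theorem 1]: for $g\ge3$, a finite morphism $A\to\mathbb P^{d-1}$ ramifies in dimension at least $2g-d$, and fails to be an embedding in dimension at least $2g+1-d$. Nonemptiness for $d=2g+2$ follows from part 1. ∎

## 6. Base point freeness

If $\chi\le g$, the sections of the ample bundle $L$ have a common zero.

Suppose $d_1=1$, and let $\mathbf e_i$ be the standard basis of $\mathbb C^g$. At the point
$$z_*=(\tau\mathbf e_1+\mathbf e_1)/2, \tag{7}$$
every $\theta_k$ with $2k\in\mathbb Z^g$ vanishes, because its value is a multiple of an odd theta constant. So $z_*$ is a base point if $d_g\le2$. This proves necessity in Theorem B.

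For sufficiency, delete all $g-s$ entries equal to $1$ and apply Proposition 4(a). If $\chi>g$, then $g-s+1\le\chi-s$. So it remains to prove the following lemma. Its proof is a variant of Terracini's classical argument on contact loci.

**Lemma 6.** *Let $(B,L)$ be very general of dimension $s$. Suppose all entries of its type are at least $2$, and not all are equal to $2$. If $T$ is affinely independent and $|T|\le\chi-s$, then $(T,\emptyset)$ is not bad.*

*Proof.* The case $s=1$ is clear, so let $s\ge2$. Write $L=N^t$, where $N$ generates $\operatorname{NS}(B)$ and $t\ge2$. If $t=2$, then $\chi(N)\ge2$, so $|N|$ has no fixed divisor. By the theorems of Lefschetz and Ohbuchi, $L$ is very ample.

Suppose $(T,\emptyset)$ is bad. By affine independence, the closed set of linearly dependent tuples in $B^{|T|}$ surjects onto the quotient $B^{|T|}/B$ by diagonal translations. Let $m\le\chi-s$ be minimal such that this holds for $B^m$. Since $L$ is very ample, $m\ge3$.

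Choose a component $W$ of the dependent locus that surjects onto $B^m/B$. Then $\dim W\ge(m-1)s$. By minimality, a general $(p_1,\dots,p_m)\in W$ satisfies a unique relation $\sum c_i\Theta(p_i)=0$ up to scale, and all $c_i$ are nonzero. Replace $W$ by a small smooth Zariski open subset.

Let $V$ be the span of the $\Theta(p_i)$. Differentiating the relation shows that the map
$$\bigoplus_iT_{p_i}B\to\mathbb C^\chi/V,\qquad(v_i)\mapsto\sum_ic_i\,\partial_{v_i}\Theta(p_i),$$
kills the tangent space of $W$. So it has rank at most $s$. The sections singular at all the $p_i$ therefore form a space of dimension at least $\chi-(m-1)-s\ge1$. These spaces form a vector bundle $\mathcal I$ over $W$.

Let $Y\subset H^0(L)$ be the closure of the image of $\mathcal I$, and let $k$ be its codimension. Let $\sigma\in Y$ be general. A component $Q\subset B^m$ of the fibre of $\mathcal I$ over $\sigma$ satisfies
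$$\dim Q\ge(m-2)s+k-m+1. \tag{8}$$

By generic smoothness, every $\dot\sigma\in T_\sigma Y$ lifts to a tangent vector of $\mathcal I$ at each point of $Q$. Differentiate $\sigma(p_i)=0$ and use $d\sigma(p_i)=0$. This gives $\dot\sigma(p_i)=0$.

Hence the closures $\Sigma_1,\dots,\Sigma_m$ of the projections of $Q$ lie in the linear space $\mathbb P^{k-1}$ cut out by $T_\sigma Y$. In particular $k\ge m-1$. Let $\Sigma$ be one of the $\Sigma_i$ of largest dimension $e$. Then $me\ge\dim Q>0$. Also $e\le s-1$, since $\sigma\neq0$ is singular along $\Sigma$.

We claim that $k-1\ge2e$. By Fulton–Hansen [FH], an unramified morphism from an irreducible projective variety of dimension $e$ to $\mathbb P^{k-1}$ is an embedding if $k-1<2e$. Apply this to a component $\Sigma'$ of $[n]^{-1}\Sigma$, mapping onto $\Sigma$. We would get $L^e\cdot\Sigma=n^{2e}(L^e\cdot\Sigma')$, which is impossible for large $n$.

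Now (8) gives
$$me\ge(m-2)s+k-m+1\ge(m-2)(s-1)+2e .$$
Since $m\ge3$ and $e\le s-1$, this forces $e=s-1$ and $k=2s-1$.

So $\Sigma$ is a divisor. Its class is $lN$ with $1\le l\le t/2$, since $\sigma$ vanishes doubly along it. All sections in $T_\sigma Y$ vanish on $\Sigma$, and therefore
$$2s-1\ge\chi-h^0(L-\Sigma)\ge\chi(N)\,\big(t^s-(t-1)^s\big).$$
The right side is at least $2(2^s-1)$ if $t=2$, and at least $3^s-2^s$ if $t\ge3$. Both numbers exceed $2s-1$. This contradiction proves the lemma, and Theorem B. ∎

## 7. Very ampleness for arbitrary types

Let $\mu_I(D)$ and $\mu_{II}(D)$ be the smallest lengths of bad patterns of types I and II. For $c>0$, consider the property
$$\mu_I(D)\ge4+c\,\chi(D),\qquad\mu_{II}(D)\ge6+c\,\chi(D). \tag{$H_c$}$$
Proposition 1 gives
$$\mu_I(D,\ell)\ge\ell\min\{\mu_I(D)-2,\ \mu_{II}(D)-4\},\qquad\mu_{II}(D,\ell)\ge\ell\,(\mu_{II}(D)-3).$$
So $(H_c)$ is preserved when we append an entry $\ell\ge2$. For $d\ge7$, the tuple $(d)$ satisfies $(H_c)$ with $c=1-6/d$. Smaller entries need other starting tuples.

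**Lemma 7.** *The tuples $(5,5)$, $(3,6)$, $(6,6)$, $(4,4)$, $(3,3,3)$ and $(2,6)$ satisfy $(H_{1/27})$.*

*Proof.* **Step 1.** *If all $d_i\ge3$, then $\mu_I,\mu_{II}\ge2+\sum(d_i-2)$.*

Specialize a bad pattern to a product of elliptic curves $\prod E_i$, with $a$ injective in every factor. Dependent realizations have a dependent limit of the same length. This limit realizes the same pattern or, if points collide, a pattern of type II. Let $Z$ be a minimal dependent subscheme of the limit. It is again a realization.

Fix $p\in Z$, and let $Z'\subset Z$ have colength one at $p$. By minimality, every section vanishing on $Z'$ vanishes on $Z$. List the points of $Z'$ with multiplicity.

Say that the $i$-th factor *accepts* an entry $q$ if $q_i\ne p_i$, or if $q=p$ and $v_i\ne0$. Each factor refuses at most one entry, and each entry is accepted by some factor. Suppose the list has at most $\sum(d_i-2)$ entries. By Hall's marriage theorem, we can assign each entry to a factor accepting it, with at most $d_i-2$ entries assigned to $E_i$.

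On each $E_i$, choose a section vanishing at the assigned points, with its other zeros general. The product of these sections vanishes on $Z'$ but not on $Z$, a contradiction.

This settles the first three tuples. For the other three it suffices to prove $\mu_I\ge5$ and $\mu_{II}\ge7$.

**Step 2.** *The tuples $(4,4)$ and $(3,3,3)$.*

Step 1 gives $\mu_I\ge5$. Let $Z$ be as above, of type II and length at most $6$. Pad the list to five entries by points with new labels. Order the factors so that $v$ is nonzero on the last one. Assign one entry to the last factor, choosing $p$ if it is on the list.

Order the labels $\nu_1,\dots,\nu_4$ of the remaining entries by an injective homomorphism $\Gamma\to\mathbb R$. No label occurs three times, so $\nu_1<\nu_3$ and $\nu_2<\nu_4$. If we prescribe $d_i-1$ zeros on $E_i$, the last zero equals $p_i$ for at most one value of the sum of their labels.

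For $(4,4)$, the triples $\{1,2,3\}$ and $\{2,3,4\}$ have different sums. So one of them can be assigned to the first factor, and the remaining entry to the second.

For $(3,3,3)$, the pairs $\{1,2\}$, $\{1,4\}$, $\{3,4\}$ have distinct sums, and so do their complements. So one of these pairs can be assigned to the first factor, and its complement to the second.

In both cases we get the same contradiction as in Step 1.

**Step 3.** *The tuple $(2,6)$.*

Here $L^2=24$, and every curve on the very general surface has degree at least $12$. By Beltrametti–Sommese [BS], if $L$ is ample on an abelian surface, $L^2\ge4k+5$, and some subscheme of length $k+1$ is dependent, then there is a curve of degree less than $2k+2$. Taking $k=3$ gives $\mu_I\ge5$.

Suppose a pattern $[S,U]$ of length at most $6$ is bad. Apply §3 with $D=(6)$ and $\ell=2$. Both patterns $P_j$ have length at least $6$, so (5) forces
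$$\sum_{\nu\in U}(|M(w_\nu)|-1)=2,\qquad\sum_{s\in S}(|F(w_s)|-2)=4 .$$
In particular $U\ne\emptyset$, so $|S|\le2$. Lemma 2(a), applied to $S\cup U$, shows that each $M(w_s)$ with $s\in S$ is a singleton. It also shows that some $M(w_\nu)$ contains two consecutive integers.

The ratio $x_{n-1}x_{n+1}/x_n^2$ is independent of $w$ and has period $2$ in $n$. It is bounded at those two consecutive integers, hence for every $n$. So if $M(w_s)=\{n\}$, the orders of magnitude of the $x_k$ decrease strictly as $k$ moves away from $n$. The only possible adjacent pairs are therefore $e_n,f_n$ and $e_n,e_{n\pm1}$.

Thus $|F(w_s)|\le4$. Equality requires $x_{n-1}$ and $x_{n+1}$ to have the same order of magnitude, which forces $y_s=n$. By (1), this happens for at most one $s$. So the second sum is at most $3$, a contradiction. ∎

**Proof of Theorem C.** The types $(1,\dots,1,2,\dots,2)$ have base points. For $(1,\dots,1,2,\dots,2,4)$, only functions $\theta_k$ with $k_g\equiv\pm\frac14$ can be nonzero at the point (7). Hence $\Theta(z_*+2\mathbf e_g)=-\Theta(z_*)$, although $2\mathbf e_g\ne0$ in $A$. So neither family is ever very ample.

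Let $D$ be any other type satisfying one of the two inequalities. Obtain $D_0$ by deleting its $1$'s.

If $d_g\ge7$, then $D_0$ satisfies $(H_c)$ with $c=1-6/d_g\ge1/7$. If $d_g\le6$, then $\chi\ge54g$, and $D_0$ contains one of the tuples of Lemma 7. It then satisfies $(H_c)$ with $c=1/27$.

In all cases $c\chi\ge2g$. So every bad pattern for $D_0$ has length at least $2g+4$. If the general $L$ were not very ample, Proposition 4(c) would give one of length at most $2g+2$. ∎

## References

[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[BS] M. Beltrametti, A. Sommese, *Zero cycles and $k$th order embeddings of smooth projective surfaces*, Sympos. Math. 32 (1991), 33–48.

[DHS] O. Debarre, K. Hulek, J. Spandaw, *Very ample linear systems on abelian varieties*, Math. Ann. 300 (1994), 181–202.

[FH] W. Fulton, J. Hansen, *A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings*, Ann. of Math. 110 (1979), 159–166.

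[HT] J.-M. Hwang, W.-K. To, *Buser–Sarnak invariant and projective normality of abelian varieties*, arXiv:1003.0742.

[I1] A. Ito, *Higher syzygies on general polarized abelian varieties of type $(1,\dots,1,d)$*, arXiv:2011.09687.

[I2] A. Ito, *Projective normality and basepoint-freeness thresholds of general polarized abelian varieties*, arXiv:2204.10035.

[Iy] J. N. Iyer, *Linear systems on abelian varieties of dimension $2g+1$*, Proc. Amer. Math. Soc. 130 (2002), 959–962.

[NR] D. S. Nagaraj, S. Ramanan, *Polarisations of type $(1,2,\dots,2)$ on abelian varieties*, Duke Math. J. 80 (1995), 157–194.

[PP] G. Pareschi, M. Popa, *Regularity on abelian varieties III: further applications*, arXiv preprint, 2003.

[R] S. Ramanan, *Ample divisors on abelian surfaces*, Proc. London Math. Soc. 51 (1985), 231–245.
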